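\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{para}[thm]{\bf}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Analytic variation in the slope]{Analytic variation in the slope and adjoint $\cL$-invariants in the deeply ramified case}
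\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke eigenvalues of newforms with a fixed, sufficiently ramified nebentypus at an odd prime $p$ are $p$-adic analytic in two variables, the weight and the slope. No condition is imposed on the residual representation. We deduce that the adjoint $\cL$-invariant is non-zero, as conjectured by Greenberg in the ordinary case, for all but a bounded number of these forms in each weight. We also show that their eigensystems equidistribute $p$-adically as the weight grows, and we prove a theorem of Skolem-Mahler-Lech type for them. The proof combines the halo theorem with a Hartogs argument on the infinite fern.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $f$ a cuspidal newform of weight $k$ and level divisible by $p$. Suppose that its slope $v(a_p(f))$ is less than $k-1$. Then $f$ lies in a unique Coleman family, along which $a_p$ is an analytic function of the weight. Put
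\[\cL(f)=-\frac{2}{a_p}\cdot\frac{da_p}{dk}\Big|_f .\]

\begin{conj}\label{conj}
$\cL(f)\neq 0$.
\end{conj}

For ordinary $f$, Hida \cite{Hid04} identified this number, under some hypotheses, with the $\cL$-invariant of the adjoint representation defined by Greenberg \cite{Gre94}. The statement is then Greenberg's non-vanishing conjecture. Benois \cite{Ben11} extended Greenberg's definition beyond the ordinary case, and Mok \cite{Mok12} extended Hida's formula to forms of finite slope. We take the formula as our definition.

An affinoid family on which $a_p$ is not constant contains only finitely many counterexamples. This gives no bound in any given weight. The number of different slopes in weight $k$ grows with $k$, so one has to control infinitely many families at once. We do this when the nebentypus is sufficiently ramified at $p$.

Fix $N$ prime to $p$ and a Dirichlet character $\psi$ of conductor $p^m$. Let $\cF_k$ be the collection of newforms of weight $k$ and level $Mp^m$, for some $M\mid N$, whose nebentypus has $p$-part $\psi$. We count each one with its multiplicity at level $Np^m$, which is the number of divisors of $N/M$. The size of $\cF_k$ grows linearly in $k$, except that $\cF_k$ is empty for one parity of $k$ when $N\le2$. \emph{Throughout the paper we assume $m\ge m_0$}, where $m_0=m_0(N,p)\ge2$ comes from the radius in the halo theorem (see \ref{mzero}).

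\begin{thm}\label{thmL}
There is a constant $B=B(N,\psi)$ such that, for every $k\ge2$, at most $B$ forms $f\in\cF_k$ of slope less than $k-1$ have $\cL(f)=0$.
\end{thm}

The number of forms of slope $k-1$ is bounded too. So Conjecture \ref{conj} holds for a proportion $1-O(1/k)$ of the forms of weight $k$.

Theorem \ref{thmL} comes from our main result, which says that Coleman families of \emph{different} slopes fit together into a single analytic family. Write $\cF(k,s)$ for the forms of slope $s$ in $\cF_k$. For such a form put $u(f)=p^{-s}a_p(f)$. Let $\cH$ be the ring of polynomials over $\cO_{\Cp}$ in $u^{\pm1}$, the Hecke operators $T_n$ with $(n,Np)=1$, and the diamond operators modulo $N$. For $t\in\cH$ set
\[P_t(k,s;X)=\prod_{f\in\cF(k,s)}\bigl(X-t(f)\bigr).\]
We call $(k,s)\in\Z\times\Q$ \emph{interior} if $0<s<k-1$. We also put
\[\nu=\frac{1}{(p-1)p^{m-2}},\qquad r=1-\nu,\qquad e=\begin{cases}p-1&\text{if }p\ge5,\\ 6&\text{if }p=3.\end{cases}\]

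\begin{thm}\label{thmA}
Let $t\in\cH$ and let $(k_0,s_0)$ be interior.
\begin{enumerate}
\item Let $n\ge0$. If $(k,s)$ is interior and both $k-k_0$ and $s-s_0$ lie in $(p-1)p^n\Z$, then $|\cF(k,s)|=|\cF(k_0,s_0)|$ and
\[P_t(k,s;X)\equiv P_t(k_0,s_0;X)\mod p^{n+r}.\]
\item There is a monic polynomial $P(x,y;X)$ over the Tate algebra $\Cp\langle x,y\rangle$ such that
\[P_t(k_0+ey,\,s_0+ex;\,X)=P(x,y;X)\]
for all integers $x,y$ for which $(k_0+ey,s_0+ex)$ is interior.
\end{enumerate}
\end{thm}

In particular there are Kummer congruences inside a single space of cusp forms: forms whose slopes are $p$-adically close can be paired so that they are congruent modulo a high power of $p$ (corollary \ref{match}).

The case $s=s_0$ of Theorem \ref{thmA} follows from Coleman's theory and the halo theorem. The latter was proved by Liu-Wan-Xiao \cite{LWX17} for definite quaternion algebras and by Diao-Yao \cite{DY23} for $\mathrm{GL}_2$. The equality of cardinalities in (1) is also known. It amounts to the fact that the slopes form arithmetic progressions; see \cite{WXZ17}, \cite{BP16}, \cite{LWX17}, \cite{DY23}. As far as we know, the congruences and the analyticity in $s$ are new. Congruences of a different kind within one weight, between forms that are Steinberg at $p$, are studied by Conti-Gr\"af \cite{CG26}.

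A second application concerns the $p$-adic distribution of eigenforms as the weight grows. Questions of this type were raised by Gouv\^ea \cite{Gou01} and Buzzard-Gee \cite{BG16}. In level prime to $p$, under hypotheses on the residual representation, Liu-Truong-Xiao-Zhao \cite{LTXZ23} found the distribution of the slopes, and Bao-Bergdall-Levin \cite{BBL26} counted the modular points on each component of a local deformation space. In our setting we obtain the distribution of the eigenvalues themselves. Let $\cE$ be the set of $\cO_{\Cp}$-algebra maps $\cH\to\cO_{\Cp}$ with the sup metric, and let $\lambda_f\in\cE$ be the eigensystem of $f$. Put $\cZ=\varprojlim_n\Z/(p-1)p^n\Z$.

\begin{thm}\label{thmE}
There are compactly supported finite measures $\mu_\kappa$ on $\cE$, for $\kappa\in\cZ$, with the following property. If $k\to\infty$ and $k\to\kappa$ in $\cZ$, then
\[\frac1k\sum_{f\in\cF_k}\delta_{\left(v(a_p(f))/k,\ \lambda_f\right)}\]
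converges weakly to the product of Lebesgue measure on $[0,1]$ with $\mu_\kappa$. For all but finitely many $\kappa$, the measure $\mu_\kappa$ has no atoms.
\end{thm}

A third application describes which forms satisfy a Zariski closed condition. Let $\T$ be the inverse limit over $K$ of the $\Z_p$-algebras generated by the $T_n$, $(n,Np)=1$, acting on our forms of weight at most $K$.

\begin{thm}\label{thmS}
Let $Z\subseteq\Spec\T$ be closed. Let $\Sigma$ be the set of interior pairs $(k,s)$ such that some form in $\cF(k,s)$ lies on $Z$. Then $\Sigma$ is the union of
\begin{itemize}
\item the interior points of finitely many translates of subgroups of $\Z^2$, and
\item a set having $O_\varepsilon(K^{1/2+\varepsilon})$ elements with $k\le K$, for every $\varepsilon>0$.
\end{itemize}
\end{thm}

Here is the idea behind Theorem \ref{thmA}. As in the infinite fern of Gouv\^ea-Mazur \cite{GM98}, two Coleman families pass through a form of interior slope $s$. Along one of them $s$ is constant. Along the other, which comes from the Atkin-Lehner twin, $s'=k-1-s$ is constant. So it is natural to index forms by $(s,s')$. The argument then has two steps:
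\begin{enumerate}
\item The halo theorem shows that each coefficient of $P_t$ is analytic in $s'$ for fixed $s$, and in $s$ for fixed $s'$. The radius and the bound do not depend on the fixed variable.
\item A function on $\N^2$ that is separately analytic with uniform bounds is jointly analytic.
\end{enumerate}
The papers cited above apply the same two symmetries to dimensions. We apply them to characteristic polynomials. Once $u$ is analytic in $(k,s)$, the forms with $\cL(f)=0$ lie over finitely many analytic curves in $\Z_p^2$, and Theorem \ref{thmL} follows.

\begin{rem}
We do not prove Conjecture \ref{conj} for every form, and we do not compute $B$. Our method does not cover $m<m_0$, or level prime to $p$, because the first step is not available there.
\end{rem}

In section \ref{sec2} we recall the two families and prove the estimate needed in the first step. Theorem \ref{thmA} is proved in section \ref{sec3} and Theorem \ref{thmL} in section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorems \ref{thmE} and \ref{thmS}, and a consequence for the characteristic $p$ boundary of the eigencurve.

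\subsection*{Notation}
We fix embeddings of $\overline{\Q}$ into $\mathbb{C}$ and $\Cp$, and write $\cO=\cO_{\Cp}$. The valuation $v$ is normalized by $v(p)=1$. We fix a homomorphism $s\mapsto p^s$ from $\Q$ to $\Cp^\times$ extending the usual one on $\Z$. The set $\N$ contains $0$.

For a function $F$ of an integer variable $x$, we write $\Delta_xF$ for $F(x+1)-F(x)$. An inequality $v(F)\ge c$ means that it holds at every point.

We often use Strassman's theorem: a non-zero $\sum a_ix^i\in\Cp\langle x\rangle$ has at most $n$ zeros in $\cO$, where $n$ is the largest index for which $|a_n|$ is maximal.

\section{Two families through a newform}\label{sec2}

\subsection{Twins}

\begin{para}
Let $S_k(\psi)$ be the space of cusp forms over $\Cp$ of weight $k$, level $\Gamma_1(N)\cap\Gamma_0(p^m)$ and character $\psi$ at $p$. We add $\psi$ to the notation for $\cF_k$ and $P_t$ when necessary. Since $\psi$ is primitive, $S_k(\psi)$ has a basis consisting of the $f(q^j)$, where $f\in\cF_k$ has level $Mp^m$ and $j\mid N/M$. The operators $U_p$, $T_n$ and $\langle d\rangle$ act on $f(q^j)$ by the same scalars as on $f$. Hence $P_t(k,s;X)$ is the characteristic polynomial of $t$ on the slope $s$ part of $S_k(\psi)$, where $u$ acts as $p^{-s}U_p$.

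Let $f\in\cF_k(\psi)$ have nebentypus $\epsilon\psi$, with $\epsilon$ of conductor dividing $N$. By Theorems 4.6.16 and 4.6.17 of \cite{Miy89}, there is a newform $f^*$ of the same weight and level, with nebentypus $\epsilon\psi^{-1}$, such that
\[a_n(f^*)=\psi(n)^{-1}a_n(f)\quad(p\nmid n),\qquad a_p(f)\,a_p(f^*)=\epsilon(p)\,p^{k-1}.\]
We have $f^{**}=f$. Thus $f\mapsto f^*$ is a bijection $\cF_k(\psi)\to\cF_k(\psi^{-1})$. It respects multiplicities and sends slope $s$ to slope $k-1-s$.
\end{para}

\begin{lem}\label{twin}
Let $\iota$ be the $\cO$-algebra automorphism of $\cH$ given by
\[\iota(T_n)=\psi(n)T_n,\qquad\iota(\langle d\rangle)=\langle d\rangle,\qquad\iota(u)=\langle p\rangle u^{-1}.\]
Then $P_{t,\psi}(k,s;X)=P_{\iota(t),\psi^{-1}}(k,k-1-s;X)$.
\end{lem}

\begin{proof}
It is enough to check that $t(f)=\iota(t)(f^*)$ for the generators $t$. For $T_n$ and $\langle d\rangle$ this is immediate. For $t=u$ the right hand side is $\epsilon(p)p^{k-1-s}/a_p(f^*)=p^{-s}a_p(f)$.
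\end{proof}

\subsection{The halo theorem}

\begin{para}
Let $\cW$ be the rigid space of continuous characters $\chi$ of $\Z_p^\times$. It is a union of $p-1$ open unit discs, each with coordinate $T=\chi(\exp p)-1$. To weight $k$ and character $\psi$ we attach the point $\chi_k:z\mapsto z^{k-2}\psi(z)$. Its component depends only on $k$ modulo $p-1$. Its coordinate
\[T(k)=\psi(\exp p)\exp((k-2)p)-1\]
has valuation $\nu$, because $\psi(\exp p)$ has order $p^{m-1}$.
\end{para}

\begin{thm}[{Diao-Yao \cite[Theorem 1.2]{DY23}}]\label{halo}
There is $\nu_0\in(0,1]$ with the following property. Over
\[\cW^\circ=\{0<v(T)<\nu_0\},\]
the eigencurve of tame level $N$ is a disjoint union of pieces $\mathcal{X}_1,\mathcal{X}_2,\dots$, each finite and flat over $\cW^\circ$. There are rational numbers $0\le\alpha_1\le\alpha_2\le\cdots$ tending to infinity such that $v(a_p)=\alpha_i\,v(T)$ on $\mathcal{X}_i$.
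\end{thm}

\begin{para}\label{mzero}
We let $m_0$ be the least $m\ge2$ for which $\nu<\nu_0$.

Fix a component of $\cW$ and a rational number $\alpha\ge0$. Let $D(T,X)$ be the Fredholm series of $U_p$ on overconvergent cusp forms over this component. By Theorem \ref{halo}, the locus $v(a_p)=\alpha v(T)$ is open and closed in the spectral curve over $\cW^\circ$, and it is finite over $\cW^\circ$. Over each affinoid it is therefore cut out by a polynomial factor of $D$ that is coprime to the complementary factor. Riesz theory (\cite[Part A]{Col97b}, \cite{Buz07}) then gives a vector bundle $\cM_\alpha$ on the annulus, defined over $\Q_p$ and equipped with a Hecke action. Its fibre at $\chi$ is the space of overconvergent cusp forms of weight $\chi$ and slope $\alpha v(T)$.

Take $\alpha=s/\nu$. The fibre of $\cM_\alpha$ at $\chi_k$ contains the slope $s$ part of $S_k(\psi)$. If $(k,s)$ is interior, the two spaces are equal. Indeed, overconvergent forms of slope less than $k-1$ are classical by \cite{Col97a}, and Eisenstein series of this level and character have slope $0$ or $k-1$.
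\end{para}

\begin{cor}\label{extreme}
The sizes of $\cF(k,0)$ and $\cF(k,k-1)$ are bounded independently of $k$.
\end{cor}

\begin{proof}
The first is at most the rank of $\cM_0$. For the second, pass to twins.
\end{proof}

\subsection{A uniform estimate in the weight}

The point of the next statement is that its bounds do not involve $s$.

\begin{prop}\label{onevar}
Let $(k_0,s)$ be interior and $t\in\cH$. The degree of
\[P_t(k_0+(p-1)y,s;X)\]
is independent of $y\in\N$. Each of its coefficients $F(y)$ satisfies
\begin{enumerate}
\item $v(F(y)-F(y'))\ge n+r$ whenever $y\equiv y'\bmod p^n$;
\item $v(\Delta_y^jF)\ge rj$ for all $j\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T_0=T(k_0)$, and let $\Omega$ be the open disc $v(T-T_0)>\nu$ in the component of $\chi_{k_0}$. We have $v(T)=\nu$ on $\Omega$. So $\Omega\subset\cW^\circ$, and every fibre of $\cM_{s/\nu}$ over $\Omega$ has slope $s$. It follows that $u=p^{-s}U_p$ is an automorphism of $\cM_{s/\nu}|_\Omega$ whose eigenvalues are units. The other generators of $\cH$ have integral eigenvalues. Hence the coefficients of
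\begin{equation}\label{Q}
Q_{t,s}(T,X)=\det\bigl(X-t\mid\cM_{s/\nu}|_\Omega\bigr)
\end{equation}
are analytic functions on $\Omega$ bounded by $1$. Each of them can be written as $\sum_{i\ge0}g_iw^i$, with $g_i\in\cO$ and $w=p^{-\nu}(T-T_0)$.

Put $\gamma=\exp((p-1)p)$, so that $v(\gamma-1)=1$. At the weight $k_0+(p-1)y$ we have
\[w=w(y)=p^{-\nu}(1+T_0)(\gamma^y-1).\]
This point lies in $\Omega$. By \ref{mzero}, the polynomial $Q_{t,s}$ specializes there to $P_t(k_0+(p-1)y,s;X)$. This proves the claim about the degree, and shows that $F(y)=\sum_ig_iw(y)^i$. If $y\equiv y'\bmod p^n$, then $v(w(y)-w(y'))\ge n+1-\nu$, which gives (1).

For (2), consider $\Delta_y^j(\gamma^y-1)^i$. It is divisible by $p^i$, because all values of $(\gamma^y-1)^i$ are. It is also divisible by $p^j$, because $(\gamma^y-1)^i$ is an integral combination of the functions $\gamma^{ly}$, and $\Delta_y^j\gamma^{ly}=(\gamma^l-1)^j\gamma^{ly}$. Therefore
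\[v\bigl(\Delta_y^j(w^i)\bigr)\ge\max(i,j)-i\nu\ge r\max(i,j).\]
Summing over $i$ gives (2).
\end{proof}

\section{Variation in the slope}\label{sec3}

\subsection{Separately analytic functions}

The following form of Hartogs' theorem is an elementary consequence of the work of Mahler and Amice. Note that $r\ge3/4$ if $p\ge5$, and $r\ge1/2$ if $p=3$. Put $h=0$ if $p\ge5$ and $h=1$ if $p=3$, so that $e=(p-1)p^h$.

\begin{lem}\label{hartogs}
Let $F:\N^2\to\cO$ satisfy $v(\Delta_x^iF)\ge ri$ and $v(\Delta_z^jF)\ge rj$ for all $i,j\ge0$. Then $F$ extends continuously to $\Z_p^2$. For all $x_0,z_0\in\Z_p$, the function $F(x_0+p^hx,z_0+p^hz)$ is given by an element of $\Cp\langle x,z\rangle$.
\end{lem}

\begin{proof}
Let $c_{ij}=(\Delta_x^i\Delta_z^jF)(0,0)$. The two difference operators commute, and neither increases the sup norm. Hence $v(c_{ij})\ge r\max(i,j)$. Newton's formula
\[F(x,z)=\sum_{i,j\ge0}c_{ij}\binom xi\binom zj\]
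holds on $\N^2$, and the series converges uniformly on $\Z_p^2$.

By \cite{Ami64}, the polynomial $\lfloor i/p^h\rfloor!\binom{x_0+p^hx}{i}$ has coefficients in $\Z_p$. The factorial has valuation at most $i/e$. So after the substitution, all coefficients of the $(i,j)$ term have valuation at least
\[r\max(i,j)-\frac{i+j}{e}\ \ge\ \Bigl(r-\frac2e\Bigr)\max(i,j).\]
Since $r>2/e$, the series converges in the Tate algebra.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{para}\label{proofA}
Write $s'=k-1-s$. The interior pairs correspond to pairs $(s,s')$ of positive rational numbers whose sum is an integer. Let $\sigma,\sigma'\in(0,p-1]$ be congruent to $s_0$ and $k_0-1-s_0$ modulo $(p-1)\Z$. The interior pairs congruent to $(k_0,s_0)$ modulo $p-1$ are exactly those with
\[s=\sigma+(p-1)x,\qquad s'=\sigma'+(p-1)z,\qquad(x,z)\in\N^2.\]
We regard $P_t(k,s;X)$ as a function of $(x,z)$.

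For fixed $x$, proposition \ref{onevar} applies to it as a function of $z$. By lemma \ref{twin}, it equals $P_{\iota(t),\psi^{-1}}(k,s';X)$. So for fixed $z$, proposition \ref{onevar} for the character $\psi^{-1}$ applies to it as a function of $x$. Consequently its degree is constant on $\N^2$, and each coefficient $F(x,z)$ satisfies both estimates of that proposition in each variable.

Changing one variable at a time, the first estimate gives part (1). The second estimate is the hypothesis of lemma \ref{hartogs}. That lemma shows that $F$ is given by an element of the Tate algebra in the variables $(s-s_0)/e$ and $(s'-s_0')/e$, where $s_0'=k_0-1-s_0$. The sum of these variables is $(k-k_0)/e$, so a linear change of variables gives part (2).\qed
\end{para}

\begin{rem}\label{limits}
Let $\widehat{\cH}$ be the $\cO$-algebra of functions on $\bigcup_k\cF_k$ that are pointwise limits of sequences in $\cH$. Both estimates used in \ref{proofA} pass to pointwise limits. Hence Theorem \ref{thmA} holds for all $t\in\widehat{\cH}$. This includes every $t\in\T$.
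\end{rem}

\subsection{Congruences between individual forms}

\begin{para}\label{finiteclasses}
Every interior pair is congruent modulo $p-1$ to one with $k\le2p-1$. By Theorem \ref{thmA}, only finitely many classes of interior pairs modulo $e$ have $\cF(k,s)\neq\emptyset$. Moreover there is $d\ge1$ such that $|\cF(k,s)|\le d$ for all interior $(k,s)$.

For $\lambda,\lambda'\in\cE$, put $v(\lambda,\lambda')=\inf_{t\in\cH}v(\lambda(t)-\lambda'(t))$. Given finitely many newforms, a single $t\in\cH$ attains this infimum for all pairs among them. To see this, note that the infimum may be taken over the generators of $\cH$. Their values lie in a finite extension of $\Q_p$, so each pair has a generator attaining it. A linear combination of these generators whose coefficients have sufficiently general residues then works.
\end{para}

\begin{cor}\label{match}
Let $(k,s)$ and $(k_1,s_1)$ be interior and congruent modulo $(p-1)p^n$. There is a bijection $f\mapsto f_1$ from $\cF(k,s)$ to $\cF(k_1,s_1)$ with
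\[v(\lambda_f,\lambda_{f_1})\ge(n+r)/d.\]
\end{cor}

\begin{proof}
Choose $t$ as in \ref{finiteclasses} for the forms in both collections. Let $P$ and $P_1$ be the two characteristic polynomials. Let $a\in\cO$ and let $c$ be a rational number with $0<c<(n+r)/d$. The Gauss valuation of $P(a+p^cX)$ is
\[\sum_{P(b)=0}\min\bigl(c,v(a-b)\bigr)\le dc<n+r.\]
By Theorem \ref{thmA}, the polynomials $P(a+p^cX)$ and $P_1(a+p^cX)$ therefore have the same non-zero reduction after rescaling. So $P$ and $P_1$ have the same number of roots in $a+p^c\cO$. Taking $c$ close enough to $(n+r)/d$, we can match the roots modulo $p^{(n+r)/d}$. By the choice of $t$, this matches the eigensystems.
\end{proof}

\section{Non-vanishing of adjoint \texorpdfstring{$\cL$}{L}-invariants}\label{sec4}

\subsection{Derivatives along Coleman families}

\begin{para}\label{branch}
Let $f\in\cF(k,s)$ have level $Mp^m$, with $s<k-1$. By classicality and multiplicity one, the generalized eigenspace of $f$ in overconvergent cusp forms of tame level $M$ is one-dimensional. It therefore extends to a Hecke stable line over a small disc around $\chi_k$. The eigenvalue of $U_p$ on this line is the function $a_p$ that defines $\cL(f)$. Forms of tame level $M$ are also forms of tame level $N$. So if $s>0$, then $p^{-s}a_p$ is a root of the polynomial $Q_{u,s}$ of \eqref{Q} near $\chi_k$.
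\end{para}

\begin{lem}\label{nonconst}
Let $s>0$ and $c\in\Cp$. Then $Q_{u,s}(T,c)$ is not identically zero on $\Omega$.
\end{lem}

\begin{proof}
Suppose it is. Then $c$ is a unit, and $b=p^sc$ is an eigenvalue of $U_p$ at every point of $\Omega$. The function $D(T,b^{-1})$ is analytic on the whole component of $\cW$ and vanishes on $\Omega$, so it is zero. Thus $b$ is an eigenvalue at every weight in this component. By Theorem \ref{halo}, the ratio $s/v(T)$ is one of the $\alpha_i$ for every $T$ with $\nu_0/2<v(T)<\nu_0$. This gives infinitely many distinct $\alpha_i$ in a bounded interval, a contradiction.
\end{proof}

\begin{prop}\label{curve}
Let $(k_0,s_0)$ be interior. There is a non-zero $R\in\Cp\langle x,y\rangle$ with the following property. Let $x,y$ be integers such that $(k,s)=(k_0+ey,s_0+ex)$ is interior. If some $f\in\cF(k,s)$ has $\cL(f)=0$, then $R(x,y)=0$.
\end{prop}

\begin{proof}
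Write $A=\Cp\langle x,y\rangle$, and let $P\in A[X]$ be the polynomial of Theorem \ref{thmA} for $t=u$. Let $x_1$ be an integer with $s=s_0+ex_1>0$. Then
\begin{equation}\label{PQ}
P(x_1,y;X)=Q_{u,s}\bigl(T(k_0+ey),X\bigr)\quad\text{in }\Cp\langle y\rangle[X].
\end{equation}
Indeed, both sides lie in this ring, and they agree for all large integers $y$.

The ring $A$ is a unique factorization domain. Let $P_1,\dots,P_l\in A[X]$ be the monic irreducible factors of $P$. We claim that $\partial_yP_i\neq0$ for each $i$. Otherwise $P_i(0,y;X)$ does not depend on $y$. By \eqref{PQ}, any root $c$ of it satisfies $Q_{u,s_0}(T,c)=0$ on a subdisc of $\Omega$, hence on $\Omega$. This contradicts lemma \ref{nonconst}.

Since $P_i$ is monic, $\partial_yP_i$ has smaller degree in $X$ than $P_i$. So it is a non-zero element of the domain $A[X]/(P_i)$, which is finite free over $A$. Its norm $R_i\in A$ is therefore non-zero. This norm vanishes at every point where $P_i$ and $\partial_yP_i$ have a common root. Put $R=\prod_iR_i$.

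Now let $f\in\cF(k_0+ey_1,s_0+ex_1)$, the pair being interior, and suppose $\cL(f)=0$. Let $u(y)$ be the germ at $y_1$ of $p^{-s}a_p$ along the family through $f$. By \ref{branch} and \eqref{PQ}, we have $P(x_1,y;u(y))=0$. The ring of analytic germs is a domain, so $P_i(x_1,y;u(y))=0$ for some $i$. Differentiate this identity and use $u'(y_1)=0$. We get
\[(\partial_yP_i)(x_1,y_1;u(y_1))=0.\]
Hence $R(x_1,y_1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmL}}

\begin{lem}\label{strassman}
Let $R\in\Cp\langle x,y\rangle$ be non-zero. There is $n$ such that, for all but finitely many $y_1\in\Z_p$, the function $R(x,y_1)$ has at most $n$ zeros in $\Z_p$.
\end{lem}

\begin{proof}
Write $R=\sum_ib_i(y)x^i$. Let $g$ generate the ideal spanned by the $b_i$ in the principal ideal domain $\Cp\langle y\rangle$, and write $b_i=gc_i$. The Gauss norm is multiplicative, so $c_i\to0$. Finitely many of the $c_i$ generate the unit ideal. Hence there is $\eta>0$ with $\max_i|c_i(y_1)|\ge\eta$ for all $y_1\in\Z_p$. Choose $n$ such that $c_i$ has Gauss norm less than $\eta$ for $i>n$. Strassman's theorem gives the claim whenever $g(y_1)\neq0$, and $g$ has finitely many zeros.
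\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
By corollary \ref{extreme}, we may ignore the forms of slope $0$. By \ref{finiteclasses}, it suffices to treat one class of interior pairs modulo $e$. Apply lemma \ref{strassman} to the function $R$ of proposition \ref{curve}. Outside a finite set of weights, at most $n$ slopes in this class carry a form with $\cL(f)=0$. Each of these slopes carries at most $d$ forms. The finitely many remaining weights contain finitely many forms in total.
\end{proof}

\section{The distribution of eigenforms}\label{sec5}

\subsection{Equidistribution}

\begin{para}
Let $\sigma\in(0,1]$ be rational. The pairs of integers $(a,k)$ with $(k,\sigma+a)$ interior are dense in $\cZ^2$. Send such a pair to the multiset of eigensystems of the forms in $\cF(k,\sigma+a)$. By corollary \ref{match}, this map is uniformly continuous for the matching distance on multisets. Since $\cE$ is complete, it extends to a continuous map $(a,\kappa)\mapsto E_\sigma(a,\kappa)$ on $\cZ^2$.

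By \ref{finiteclasses}, only finitely many $\sigma$ give non-empty multisets. So all the $E_\sigma(a,\kappa)$ lie in one compact subset of $\cE$. With $da$ the Haar probability measure on $\cZ$, we define
\[\mu_\kappa=\sum_\sigma\int_{\cZ}\ \sum_{\lambda\in E_\sigma(a,\kappa)}\delta_\lambda\ da.\]
\end{para}

\begin{prop}\label{count}
Let $c\ge1$ be an integer and $V=\{\lambda:v(\lambda,\lambda_0)\ge c\}$ a ball in $\cE$. Then $\mu_\kappa(V)$ depends only on $\kappa$ modulo $(p-1)p^{dc}$. For every $k\ge2$ and every interval $I\subseteq[0,k-1]$ of length $|I|$,
\[\#\{f\in\cF_k:\ v(a_p(f))\in I,\ \lambda_f\in V\}=|I|\,\mu_k(V)+O(p^{dc}).\]
The implied constant depends only on $N$ and $\psi$.
\end{prop}

\begin{proof}
By corollary \ref{match} and continuity, the number of elements of $E_\sigma(a,\kappa)$ in $V$ depends only on $(a,\kappa)$ modulo $(p-1)p^{dc}$. This gives the first claim. For the second, sum this number over the integers $a$ with $\sigma+a\in I$. Complete periods give the main term. The incomplete period and the slopes $0$ and $k-1$ go into the error term.
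\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
On a compact subset of $[0,1]\times\cE$, a continuous function is a uniform limit of linear combinations of characteristic functions of products of an interval and a ball. So the convergence follows from proposition \ref{count} and corollary \ref{extreme}.

Suppose that $\mu_\kappa$ has an atom $\lambda$. Then, for some $\sigma$, there are infinitely many $a\in\cZ$ in one class modulo $e$ with $\lambda\in E_\sigma(a,\kappa)$. There are finitely many choices for $\sigma$ and for the classes of $a$ and $\kappa$ modulo $e$. Fix one choice, represented by an interior pair $(k_0,s_0)$. We show that it accounts for only finitely many $\kappa$.

After increasing $k_0$ by $e$, we may assume that $(k_0,s_0+e)$ is also interior. By strong multiplicity one, no form in $\cF(k_0,s_0)$ has the same eigensystem as a form in $\cF(k_0,s_0+e)$. By \ref{finiteclasses}, some $t\in\cH$ takes disjoint sets of values on these two collections. Let $P$ be the polynomial attached to $t$ by Theorem \ref{thmA}. Let
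\[G(x,x',y)\in\Cp\langle x,x',y\rangle\]
be the resultant of $P(x,y;X)$ and $P(x',y;X)$. Then $G(0,1,0)\neq0$.

By continuity, $P$ computes the characteristic polynomial of $t$ on $E_\sigma$ at all points of $\Z_p^2$. If $\kappa=k_0+ey_1$ has an atom as above, then $G(x,x',y_1)$ vanishes on $J\times J$ for an infinite set $J\subseteq\Z_p$. By Strassman's theorem in each variable, it vanishes identically. So $y_1$ is a zero of every coefficient of $G$, viewed as a series in $x$ and $x'$. Some coefficient is a non-zero element of $\Cp\langle y\rangle$, and it has finitely many zeros.
\end{proof}

\subsection{Closed conditions}

\begin{para}
We need two counting theorems. The first is the $p$-adic Pila-Wilkie theorem of Cluckers-Comte-Loeser \cite{CCL15}. Let $Y\subseteq\Z_p^2$ be subanalytic, and let $Y^{\mathrm{alg}}$ be the union of the semi-algebraic sets of pure dimension one contained in $Y$. Then $Y\setminus Y^{\mathrm{alg}}$ has $O_\varepsilon(K^\varepsilon)$ rational points of height at most $K$.

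The second is due to Bombieri-Pila \cite{BoP89}. An absolutely irreducible plane curve over $\Q$ of degree at least $2$ has $O_\varepsilon(K^{1/2+\varepsilon})$ integral points in a box of side $K$.
\end{para}

\begin{lem}\label{pw}
Let $R\in\Cp\langle x,y\rangle$ be non-zero. Outside finitely many lines, $R$ has $O_\varepsilon(K^{1/2+\varepsilon})$ zeros $(x,y)\in\Z^2$ with $|x|,|y|\le K$.
\end{lem}

\begin{proof}
Apply to the coefficients a continuous $\Q_p$-linear form $\Cp\to\Q_p$ that does not kill all of them. This reduces us to the case $R\in\Q_p\langle x,y\rangle$. Let $Y\subseteq\Z_p^2$ be the zero set of $R$.

Let $G\in\Q_p[x,y]$ be irreducible, with infinitely many zeros in $Y$. Then $G$ and $R$ have a common irreducible factor in $\Q_p\langle x,y\rangle$. Two non-proportional irreducible polynomials have no common factor in this ring, since they have only finitely many common zeros. So there are finitely many such $G$ up to scalars, and their zero sets cover $Y^{\mathrm{alg}}$.

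If one of these curves has infinitely many integral points, then it is defined over $\Q$ and absolutely irreducible. The lemma now follows from the two theorems above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
It suffices to treat the interior pairs $(k,s)=(k_0+ey,s_0+ex)$ in one class modulo $e$. Let $\mathfrak{a}\subseteq\widehat{\cH}$ be the $\cO$-span of the ideal of $Z$. By remark \ref{limits}, for each $t\in\mathfrak{a}$ there is $R_t\in\Cp\langle x,y\rangle$ with $R_t(x,y)=P_t(k,s;0)$.

We have $(k,s)\in\Sigma$ if and only if $R_t(x,y)=0$ for all $t\in\mathfrak{a}$. Indeed, if no form in $\cF(k,s)$ lies on $Z$, then a general element of $\mathfrak{a}$ is non-zero on all of them.

If all the $R_t$ are zero, the whole class lies in $\Sigma$. Otherwise apply lemma \ref{pw} to a non-zero $R_t$. It remains to consider one of finitely many lines, and we may assume that it has infinitely many integral points. Parametrize these by an affine function of $z\in\Z$. The $R_t$ restrict to elements of $\Cp\langle z\rangle$. Either all these restrictions are zero, or they have finitely many common zeros. This proves the theorem.
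\end{proof}

\begin{rem}
By proposition \ref{curve} and lemma \ref{pw}, the interior pairs with $k\le K$ that carry a form with $\cL(f)=0$ also lie on finitely many lines, apart from $O_\varepsilon(K^{1/2+\varepsilon})$ of them. We do not know how to rule out the lines.
\end{rem}

\subsection{The boundary of the eigencurve}

\begin{para}
Finally we let $m$ vary. Fix a component of $\cW$, and let $t$ be a polynomial over $\Z_p$ in the $T_n$ and the diamond operators. A coefficient of $\det(X-t\mid\cM_\alpha)$ is a Laurent series $g=\sum_{i\in\Z}g_iT^i$ over $\Q_p$ that is bounded by $1$ on $0<v(T)<\nu_0$. For any such series, $g_i\in\Z_p$ for all $i$, and
\begin{equation}\label{neg}
v(g_{-i})\ge\max(1,i\nu_0)\qquad(i>0).
\end{equation}
Reducing modulo $p$, we obtain a monic polynomial $\overline{Q}_\alpha\in\F_p[[T]][X]$. It records the Hecke eigenvalues at the characteristic $p$ boundary of the eigencurve, which is studied in \cite{AIP18}. The next result says that these eigenvalues vary continuously with the slope.
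\end{para}

\begin{cor}
Let $n\ge m_0-2$. Let $\alpha,\alpha'$ be positive rational numbers with $\alpha-\alpha'\in(p-1)^2p^n\Z$. Then
\[\overline{Q}_\alpha\equiv\overline{Q}_{\alpha'}\mod T^{(p-1)p^n-\lfloor1/\nu_0\rfloor}.\]
\end{cor}

\begin{proof}
Take $\psi$ of conductor $p^{n+2}$, so that $1/\nu=(p-1)p^n$. The slopes $\alpha\nu$ and $\alpha'\nu$ differ by a multiple of $p-1$. Choose $k$ such that $\chi_k$ lies in the given component and both slopes are less than $k-1$.

Let $g$ be a coefficient of the difference between the characteristic polynomials of $t$ on $\cM_\alpha$ and on $\cM_{\alpha'}$. By Theorem \ref{thmA},
\[v\bigl(g(T(k))\bigr)\ge1-\nu\ge1-\nu/\nu_0.\]
By \eqref{neg}, the terms of $g(T(k))$ of negative index have valuation at least $1-\nu/\nu_0$. So do the terms of non-negative index whose coefficient is divisible by $p$. Suppose the reduction of $g$ has finite order $j$. The remaining terms then sum to an element of valuation exactly $j\nu$. Hence $j\ge1/\nu-1/\nu_0$, as required.
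\end{proof}

\end{document}
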